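# Unique prime factorization for simple modules of quantum affine algebras and affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-dimensional simple module over an untwisted quantum affine algebra, with $q$ not a root of unity, is a tensor product of prime modules in a unique way. Imaginary modules are included. Affine Schur–Weyl duality then gives unique factorization for affine Hecke algebras of type $A$ and for $p$-adic general linear groups. We also obtain it for dual canonical bases of type $ADE$.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra, and let $q\in\mathbb C^\times$ not be a root of unity. Let $\mathcal C$ be the category of finite-dimensional type 1 modules over the untwisted quantum affine algebra $U=U'_q(\widehat{\mathfrak g})$. A nontrivial simple module is *prime* if it is not a tensor product of two nontrivial modules. A simple module $L$ is *real* if $L\otimes L$ is simple, and *imaginary* otherwise.

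Every simple module is a tensor product of primes. Whether the factors are unique is recorded as an open question in [BCM, §1] and [BC2, §1]. The Grothendieck ring is factorial, but this does not answer the question, since it does not show that the polynomial factors of a class come from tensor factors of the module.

**Previous results.** Uniqueness was known in the following cases:

- for $\mathfrak g=\mathfrak{sl}_2$ (Chari–Pressley [CP1]);
- for snake modules of types $A$ and $B$ (Mukhin–Young [MY]);
- in type $A$, for modules supported on one node and for alternating snake modules (Brito–Chari [BC1, BC2]), and for modules with snake support (Brito–Moura–Silva [BMS]);
- for cluster monomials in the monoidal categorifications of [HL1, KKOP2], because cluster variables are irreducible elements [GLS].

These results concern real modules. To my knowledge the question was open even for general real modules.

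**New results.**

**Theorem 1.** *Let $P_1,\dots,P_r,P'_1,\dots,P'_s\in\mathcal C$ be prime. If $P_1\otimes\cdots\otimes P_r$ is simple and isomorphic to $P'_1\otimes\cdots\otimes P'_s$, then $r=s$ and, after reordering, $P_i\cong P_i'$ for all $i$.*

Combined with Hernandez's pairwise criterion for simplicity [H], which we reprove in §6, this gives the following.

**Corollary 2.** *Tensor product is a bijection from finite multisets of primes whose pairwise tensor products are simple onto the set of simple modules, all taken up to isomorphism.*

In the next theorem, "prime" refers to the product named in each item.

**Theorem 3.** *Factorization into primes is unique up to order for:*

1. *simple modules over the affine Hecke algebras of type $A$ with parameter not a root of unity, under the induction product;*
2. *irreducible smooth complex representations of the groups $GL_n(F)$, $F$ a non-archimedean local field, under parabolic induction;*
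3. *elements of the dual canonical basis of $\mathbb C[N]$, $N$ a maximal unipotent subgroup of type $A$, $D$ or $E$, under multiplication.*

**Related work.** Du and Wan [DW] realize simple modules of affine Hecke algebras as inflations from finite-dimensional quotients, labelled by standard multipartitions. Reading a multipartition by columns gives the multisegment, and reading it by rows gives the Drinfeld polynomials of the Schur–Weyl dual module. They use this duality to turn an induction product into a tensor factorization [DW, Theorem 6.3.2].

We use affine Schur–Weyl duality to deduce Theorem 3(1) from Theorem 1, and their labelling to restate it in terms of multipartitions (§7).

**Method.** A tensor factor of a simple module $L$ gives a subalgebra of a finite-dimensional quotient $\operatorname{End}(L)$ of $U$. The study of these subalgebras in §§3–5 is the new part of the argument.

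In §3 we show that the tensor factors of $L$ correspond exactly to the $U$-stable subalgebras of $\operatorname{End}(L)$, so they form a lattice. In §4 we split $L$ canonically into a tame part, whose $R$-matrix with itself has no pole, and a wild part, and we prove Euclid's lemma for the wild part. In §5 we attach a connected reductive group to the tame part and deduce Euclid's lemma from Lie theory.

## 2. Standard facts

The algebra $U$ has generators $e_i,f_i,k_i^{\pm1}$, where $i$ runs over the set $I$ of affine nodes, with Cartan matrix $(a_{ij})$. The $k_i$ are grouplike, and
$$\Delta(x)=x\otimes1+k_i\otimes x\qquad\text{for }x\in\{e_i,\ f_ik_i\}.\tag{1}$$
Type 1 means that each $k_i$ is diagonalizable with eigenvalues in $q_i^{\mathbb Z}$. So modules in $\mathcal C$ are graded by weights in $\mathbb Z^I$.

Write $\mathbf 1$ for the trivial module. The dual $M^*$ comes with morphisms $M^*\otimes M\to\mathbf 1\to M\otimes M^*$. The space $\operatorname{End}(M)=M\otimes M^*$ of all linear endomorphisms is an algebra in $\mathcal C$. An element $x$ as in (1) acts on it by
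$$x\cdot a=xa-k_iak_i^{-1}x.\tag{2}$$

**(F1)** [CP2, FR] A simple module $L$ has a one-dimensional top weight space and is determined by its tuple $\pi_L$ of Drinfeld polynomials. These tuples generate a free abelian group $\Gamma$, written multiplicatively. For simple $M,N$, the composition factor of $M\otimes N$ containing the top weight has tuple $\pi_M\pi_N$. The Grothendieck ring is the polynomial ring on the fundamental modules.

In particular, the factors of a simple tensor product are simple, and they may be permuted and cancelled.

**(F2)** [FR; KKKO, §2.2] The universal $R$-matrix gives invertible power series
$$\mathcal R_{M,N}(z)\in\operatorname{Hom}_{\mathbb C}(M\otimes N,N\otimes M)[[z]].$$
They intertwine $M\otimes N_z$ with $N_z\otimes M$, where $N_z$ is the spectral shift of $N$. They are natural in both modules and *multiplicative*:
$$\mathcal R_{M\otimes M',N}=(\mathcal R_{M,N}\otimes1)(1\otimes\mathcal R_{M',N}),\qquad \mathcal R_{M,N\otimes N'}=(1\otimes\mathcal R_{M,N'})(\mathcal R_{M,N}\otimes1).$$
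For simple $M,N$ we have $\mathcal R_{M,N}=\alpha_{\pi_M,\pi_N}(z)R_{M,N}(z)$, where $\alpha$ is a scalar series and $R_{M,N}$ is rational and exchanges the top vectors. Moreover $R_{N,M}(z^{-1})R_{M,N}(z)=1$.

By (F1) and naturality, $\alpha$ extends to a bimultiplicative map $\Gamma\times\Gamma\to\mathbb C[[z]]^\times$.

**(F3)** There is an exact contravariant autoequivalence $\delta$ of $\mathcal C$ with $\delta(M\otimes N)\cong\delta N\otimes\delta M$, and $\delta L\cong L$ for every simple $L$.

Indeed, let $\delta M$ be $M^*$ twisted by the diagram automorphism $-w_0$ and a spectral shift. By the formula for duals of fundamental modules [AK, §1], the shift can be chosen so that $\delta$ fixes every fundamental module. It then fixes every class in the Grothendieck ring.

**Lemma 2.1.** *If $M\cong\delta M$ and $\operatorname{End}_U(M)=\mathbb C$, then $M$ is simple.*

*Proof.* A simple submodule of $M$ is also a quotient of $M$, so it is the image of an endomorphism. ∎

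## 3. Tensor factors are subalgebras

**Theorem 3.1.** *Let $0\ne M\in\mathcal C$, and let $E\subseteq\operatorname{End}(M)$ be a $U$-stable unital subalgebra. Suppose that no proper nonzero subspace of $M$ is stable under both $U$ and $E$. Then there is an isomorphism $M\cong P\otimes Q$ in $\mathcal C$ under which $E=\operatorname{End}(P)\otimes1$.*

*Proof. Step 1: $E$ is a matrix algebra.* We use a familiar argument on $q$-skew derivations; compare [GL].

Let $J$ be the radical of $E$, with $J^n=0$. Let $\partial$ and $g$ be the operators by which $x$ and $k_i$ in (1) act on $E$. Then
$$\partial(ab)=\partial(a)b+g(a)\partial(b),\qquad gJ=J,\qquad g\partial=t\partial g,\quad t=q_i^{\pm2}.$$
The first two formulas show that $J+\partial J$ is an ideal.

For $a_1,\dots,a_n\in J$, expand $0=\partial^n(a_1\cdots a_n)$. Terms in which some $a_j$ is not differentiated lie in $J$. The other terms sum to
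$$\prod_{j=1}^n(1+t+\cdots+t^{j-1})\cdot\partial(g^{n-1}a_1)\,\partial(g^{n-2}a_2)\cdots\partial(a_n).$$
Since $t$ is not a root of unity, $(\partial J)^n\subseteq J$. So $(J+\partial J)/J$ is a nilpotent ideal of $E/J$, and $\partial J\subseteq J$.

Thus $J$ is $U$-stable. The proper subspace $JM$ is stable under $U$ and $E$, so $J=0$.

The weight grading gives an action of the connected torus $(\mathbb C^\times)^I$ on $E$, which fixes each central idempotent $p$. Hence $\partial p=\partial(p^2)=2p\,\partial p$, which forces $\partial p=0$. So $pM$ is stable under $U$ and $E$, and $p\in\{0,1\}$. Therefore $E\cong\operatorname{End}(P)$ for a vector space $P$.

*Step 2: the action on $E$ comes from an action on $P$.* The homomorphism from the torus to $PGL(P)$ lifts to $GL(P)$. This grades $P$ by $\mathbb Z^I$. Let $k_i$ act in degree $\lambda$ by $q_i^{\lambda_i}$.

Each $g^{-1}\partial$ is a derivation of $\operatorname{End}(P)$, hence inner. So we can choose operators on $P$ for the elements $x=e_i,f_ik_i$ such that (2) holds. Taking homogeneous components, we may assume that each operator has the weight of $x$.

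It remains to check the quantum Serre relations and the relations
$$[e_i,f_j]=\delta_{ij}\frac{k_i-k_i^{-1}}{q_i-q_i^{-1}}.$$
Consider the Hopf algebra in which these relations are omitted. There each relator, multiplied by a suitable monomial in the $k_i$, is an element $\rho$ with $\Delta\rho=\rho\otimes1+k\otimes\rho$ for some monomial $k$ [J, Ch. 4]. Since $\rho$ acts on $E$ as zero, $\rho a=kak^{-1}\rho$ for all $a\in\operatorname{End}(P)$. Thus $\rho$ acts on $P$ as a scalar multiple of $k$.

The scalar is zero if $\rho$ has nonzero weight. For $i\neq j$, the weights $\alpha_i-\alpha_j$ and $(1-a_{ij})\alpha_i+\alpha_j$ have $i$-th coordinate $2-a_{ij}\ne0$. So only the commutation relations with $i=j$ remain, and they hold in the form
$$[e_i,f_i]=\frac{\kappa_ik_i-k_i^{-1}}{q_i-q_i^{-1}},\qquad\kappa_i\in\mathbb C.$$

Choose $v\in P$ with $e_iv=0$, $k_iv=q_i^mv$ and $f_i^lv\ne0=f_i^{l+1}v$. Expanding $e_if_i^{l+1}v=0$ gives $\kappa_i=q_i^{2(l-m)}$. Multiply $k_i$ by $q_i^{l-m}$, keeping the operators $e_i$ and $f_ik_i$ fixed. This corrects the relation and preserves (2) and the other relations. Doing so for every $i$ makes $P$ an object of $\mathcal C$, with $E\cong\operatorname{End}(P)$ as algebras in $\mathcal C$.

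*Step 3.* Put $Q=P^*\otimes_EM$, a quotient of $P^*\otimes M$ in $\mathcal C$. The action of $E$ induces a $U$-linear map $P\otimes Q\to M$. It is bijective by Morita theory for matrix algebras. ∎

For simple modules, write $A\mid L$ if $L\cong A\otimes B$ for some $B$. In that case put
$$E_A=\operatorname{End}(A)\otimes1\subseteq\operatorname{End}(L).$$
By cancellation and Schur's lemma, $E_A$ depends only on the isomorphism class of $A$.

**Corollary 3.2.** *For simple $L$, the map $A\mapsto E_A$ is an order isomorphism from the divisors of $L$ onto the $U$-stable unital subalgebras of $\operatorname{End}(L)$. Hence any two divisors have a greatest common divisor and a least common multiple. These correspond to the intersection and to the generated subalgebra.*

*Proof.* Theorem 3.1 gives surjectivity. Clearly $A\mid C$ implies $E_A\subseteq E_C$. If $E_A\subseteq E_C$, then $C$ is an $\operatorname{End}(A)$-module in $\mathcal C$, and Step 3 gives $A\mid C$. ∎

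**Lemma 3.3.** *If $A$ is prime, $A\otimes C\otimes D$ is simple and $A\mid C\otimes D$, then $A\mid C$ or $A\mid D$.*

*Proof.* Both $A\otimes D$ and $C\otimes D$ divide $A\otimes C\otimes D$. Their greatest common divisor has the form $A'\otimes D$, where $A'$ divides $A$ and $C$. If $A\nmid C$, then $A'=\mathbf 1$. Since $A$ is a common divisor of $A\otimes D$ and $C\otimes D$, it then divides $D$. ∎

## 4. The tame part and the wild part

Call a matrix of power series *regular* if it is the expansion of a rational matrix with no pole at $z=1$. Call simple modules $M,N$ *compatible*, written $M\parallel N$, if $R_{M,N}$ is regular and $R_{M,N}(1)$ is invertible. This relation is symmetric by (F2).

For $M\in\mathcal C$ and simple $N$, define the subalgebra
$$\operatorname{Reg}_N(M)=\{a\in\operatorname{End}(M):\ \mathcal R_{M,N}(a\otimes1)\mathcal R_{M,N}^{-1}\text{ is regular}\}.$$

**Lemma 4.1.** *Let $A$ and $N$ be simple.*

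*(a) If $A\otimes N$ is simple, then $A\parallel N$.*

*(b) For any $Q\ne0$, we have $A\parallel N$ if and only if $\operatorname{End}(A)\otimes1\subseteq\operatorname{Reg}_N(A\otimes Q)$.*

*(c) Let $M$ be a subquotient of a direct sum of tensor products of simple modules compatible with $N$. Suppose that the Drinfeld tuples in each product multiply to the same $\gamma$. Then $\alpha_{\gamma,\pi_N}^{-1}\mathcal R_{M,N}$ is regular and invertible at $z=1$. In particular $\operatorname{Reg}_N(M)=\operatorname{End}(M)$.*

*(d) A simple module $A\otimes B$ is compatible with $N$ if and only if both $A$ and $B$ are.*

*Proof.* Let $\mathbf r\neq0$ be the leading Laurent coefficient of $R_{A,N}$ at $z=1$. It is $U$-linear. If $\mathbf r$ is injective, the normalization on top vectors forces $\mathbf r=R_{A,N}(1)$, so $A\parallel N$. This proves (a).

For (b), multiplicativity reduces us to $Q=\mathbf 1$, and the forward implication is clear. Conversely, suppose that $\phi_a(z)=R_{A,N}(a\otimes1)R_{A,N}^{-1}$ is regular for all $a$. Then $\mathbf r(a\otimes1)=\phi_a(1)\mathbf r$, so $\ker\mathbf r=A\otimes N'$ for a proper subspace $N'$. By (1), $N'$ is a submodule of $N$, so $N'=0$.

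Statement (c) holds for tensor products by multiplicativity, and it passes to sums and subquotients by naturality. Statement (d) follows from (b) and (c). ∎

Call a simple module $L$ *tame* if $L\parallel L$, and *wild* otherwise. By (d), divisors of a tame module are tame and compatible with one another.

By (a) and (d), a divisor $T$ of $L$ is tame if and only if $T\parallel L$. By (b), this means $E_T\subseteq\operatorname{Reg}_L(L)$. Since $\operatorname{Reg}_L(L)$ is a subalgebra, least common multiples of tame divisors are tame. So **$L$ has a largest tame divisor $t(L)$**.

**Proposition 4.2.** *Let $B$ be simple with $t(B)=\mathbf 1$, and let $Y$ be a tensor product of simple modules compatible with $B$. Then every submodule of $Y\otimes B$ is $K\otimes B$ for a submodule $K\subseteq Y$. Likewise every submodule of $B\otimes Y$ has the form $B\otimes K$.*

*Proof.* For a subquotient $Z$ of $Y$, let $\rho_Z$ be the regular invertible multiple of $\mathcal R_{Z,B}$ from Lemma 4.1(c). The scalar used is the same for all $Z$.

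We claim that every morphism $f:Z\otimes B\to Z'\otimes B$, with $Z,Z'$ subquotients of $Y$, has the form $f_0\otimes1$. Let $S\subseteq\operatorname{End}(B)$ be the smallest subspace with $f\in\operatorname{Hom}_{\mathbb C}(Z,Z')\otimes S$. It is $U$-stable, since it is the image of the morphism $Z'^*\otimes Z\to B\otimes B^*$ adjoint to $f$. Naturality of $\mathcal R_{-,B}$ with respect to $f$ gives
$$(1\otimes R_{B,B})(f\otimes1)(1\otimes R_{B,B})^{-1}=(\rho_{Z'}^{-1}\otimes1)(1\otimes f)(\rho_Z\otimes1).$$
The right side is regular, so $S\subseteq\operatorname{Reg}_B(B)$. By Corollary 3.2, $S$ generates $E_T$ for a tame divisor $T$ of $B$. Hence $S\subseteq\mathbb C1$, which proves the claim.

If $Z$ is simple, the claim gives $\operatorname{End}_U(Z\otimes B)=\mathbb C$. Also $\rho_Z(1)$ identifies $Z\otimes B$ with $B\otimes Z\cong\delta(Z\otimes B)$. So $Z\otimes B$ is simple by Lemma 2.1.

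Every composition factor of $Y\otimes B$ is therefore of this form. By the claim, each nonzero submodule of $Y\otimes B$ contains $K_0\otimes B$ for some simple $K_0\subseteq Y$. The same holds for every quotient of $Y$, so the first assertion follows by induction on length. The isomorphism $\rho_Y(1)$ carries $K\otimes B$ onto $B\otimes K$, which gives the second. ∎

**Proposition 4.3.** *In any prime factorization of a simple module $L$, the product $T$ of the tame factors is $t(L)$, and the product $W$ of the wild factors satisfies $t(W)=\mathbf 1$.*

*Proof.* Let $P_1,\dots,P_s$ be the wild factors. Since they are prime, $t(P_j)=\mathbf 1$. Suppose that $W$ has a tame prime divisor $X$. Then $X\parallel W$, so $X\parallel P_j$ for all $j$.

By Proposition 4.2 and induction on $j$, each $X\otimes P_1\otimes\cdots\otimes P_j$ is simple. Repeated use of Lemma 3.3 gives $X\cong P_j$ for some $j$, a contradiction. So $t(W)=\mathbf 1$.

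Finally, $T$ is tame by Lemma 4.1(a) and (d). Hence $t(L)=T\otimes T'$, where $T'$ is a tame divisor of $W$. So $T'=\mathbf 1$. ∎

**Proposition 4.4.** *Let $L\cong A\otimes B\cong C\otimes D$ be simple, with $t(L)=\mathbf 1$ and $A$ prime. Then $A\mid C$ or $A\mid D$.*

*Proof.* Suppose $A\nmid C$. Then $D\nmid B$ by cancellation. As $A$ is prime, the least common multiple of $B$ and $D$ is $L$. So $E_B$ and $E_D$ generate $\operatorname{End}(L)$.

Let $K$ be a submodule of $C\otimes A$, and consider
$$D\otimes K\subseteq D\otimes C\otimes A\cong L\otimes A\cong B\otimes A\otimes A.$$
This submodule is stable under $E_D\otimes1$. By Proposition 4.2 with $Y=A\otimes A$, it is also stable under $E_B\otimes1$. So it equals $L\otimes A'$ for a submodule $A'\subseteq A$, and it is zero or everything. Thus $C\otimes A$ is simple, and $C\parallel A$.

If also $A\nmid D$, then likewise $D\parallel A$. Lemma 4.1(d) gives $L\parallel A$, and then $A\parallel A$. This contradicts $t(L)=\mathbf 1$. ∎

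## 5. The reductive group of a tame family

Let $X_1,\dots,X_s$ be simple modules with $X_i\parallel X_j$ for all $i,j$, including $i=j$. By Zorn's lemma, they lie in a maximal set $\mathcal S$ of isomorphism classes of simple modules with this property.

We construct a symmetric monoidal category in which these modules have duals. The construction is related in spirit to the localizations in [KKOP1].

### 5.1. A quotient category

Give $X\in\mathcal S$ degree $\pi_X\in\Gamma$, and give $X^*$ degree $\pi_X^{-1}$. A *word* is a tensor product of such modules. Let $\mathcal D_\gamma\subseteq\mathcal C$ be the full subcategory of subquotients of finite direct sums of words of degree $\gamma$. Define $\mathcal T_\gamma\subseteq\mathcal D_\gamma$ in the same way, using only words without duals. Put
$$\mathcal D=\bigoplus_{\gamma\in\Gamma}\mathcal D_\gamma,\qquad\mathcal T=\bigoplus_{\gamma\in\Gamma}\mathcal T_\gamma,$$
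with no morphisms between different degrees. These are abelian monoidal categories with exact tensor product.

For $\phi:M\otimes X\to X\otimes M$, let $\phi^\flat:X^*\otimes M\to M\otimes X^*$ be its partial transpose, formed using evaluation and coevaluation. Naturality of $\mathcal R$ with respect to coevaluation gives $\mathcal R_{X^*,Y}=(\mathcal R_{X,Y}^{-1})^\flat$.

It follows that $\alpha_{\gamma,\eta}^{-1}\mathcal R_{M,Z}$ is regular for all $M\in\mathcal D_\gamma$ and $Z\in\mathcal T_\eta$. Indeed, this holds on generators and passes to words, sums and subquotients. The values at $z=1$ define morphisms
$$c_{M,Z}:M\otimes Z\to Z\otimes M\qquad(M\in\mathcal D,\ Z\in\mathcal T),$$
natural and multiplicative in both variables. They make $\mathcal T$ a symmetric monoidal category. For $X,Y\in\mathcal S$,
$$(c_{Y,X})^\flat=c_{X^*,Y},\qquad(c_{Y^*,X})^\flat=(c_{X,Y})^*.\tag{3}$$

Call $M\in\mathcal D$ *negligible* if $c_{M,Z}=0$ for some nonzero $Z\in\mathcal T$. Negligible objects are closed under subquotients and under tensoring on either side. They are also closed under extensions: if $M'\subseteq M$, $c_{M/M',Z}=0$ and $c_{M',Z'}=0$, then $c_{M,Z\otimes Z'}=0$.

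Let $\mathcal Q$ be the Serre quotient of $\mathcal D$ by the negligible objects. It is abelian and monoidal with exact tensor product, and $\mathcal D\to\mathcal Q$ is exact and monoidal.

No nonzero object of $\mathcal T$ is negligible. So the quotient functor is faithful on $\mathcal T$, and an object of $\mathcal T$ is simple if and only if it is simple in $\mathcal Q$. Subobjects in $\mathcal Q$ lift to $\mathcal D$. Hence subquotients in $\mathcal Q$ of objects of $\mathcal T$ are isomorphic to objects of $\mathcal T$.

### 5.2. The quotient is symmetric

**Lemma 5.1.** *For $0\neq T\in\mathcal T$, the morphism $\beta=c_{T^*,T}$ is invertible in $\mathcal Q$.*

*Proof.* The symmetric group $\mathfrak S_n$ acts on $T^{\otimes n}$ through $c$. For large $n$ we have $n!>(\dim T)^{2n}$, so the group algebra does not act faithfully. Let $n=r+1\ge2$ be minimal with this property, and put $Y=T^{\otimes r}$.

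The kernel is a two-sided ideal, so it contains an element in which the identity has nonzero coefficient. Write this element as $y-y'$, with $y\in\mathbb C[\mathfrak S_r]$ and $y'$ supported outside $\mathfrak S_r$. By minimality, $Z=yY$ is a nonzero object of $\mathcal T$.

Let $w=c_{T,Y}$. The complement of $\mathfrak S_r$ in $\mathfrak S_{r+1}$ is the double coset $\mathfrak S_rw^{-1}\mathfrak S_r$, and $w^{-1}(v\otimes1)w=1\otimes v$ for $v\in\mathfrak S_r$. So $(y\otimes1)w=y'w$ is a linear combination of maps $(u\otimes1)(1\otimes v)$ with $u,v\in\mathfrak S_r$. By naturality,
$$(y\otimes1_{T^*}\otimes1_T)\,c_{T^*\otimes T,Y}=(c_{T^*,Y}\otimes1_T)\bigl(1_{T^*}\otimes(y\otimes1_T)w\bigr)$$
is a linear combination of maps
$$(u\otimes1_{T^*}\otimes1_T)(c_{T^*,Y}\otimes1_T)(1_{T^*}\otimes1_T\otimes v).$$

The map $c_{T^*,Y}\otimes1_T$ begins by applying $\beta$ to the first two factors. So all these maps kill $K\otimes Y$, where $K=\ker\beta$. Thus $c_{K,Z}=0$, and $K$ is negligible.

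By (F1), the source and target of $\beta$ have the same composition factors in each degree. So do its kernel and cokernel. The cokernel is therefore negligible too. ∎

**Lemma 5.2.** *The symmetry of $\mathcal T$ extends to a symmetry $b$ of $\mathcal Q$.*

*Proof.* Fix $X\in\mathcal S$. The families $c_{M,X}$ and $(c_{M,X})^\flat$ are natural and multiplicative in $M$, and they descend to $\mathcal Q$. They are invertible in $\mathcal Q$ for $M=Y$ and $M=Y^*$ with $Y\in\mathcal S$, by (3) and Lemma 5.1 applied to $X\oplus Y$. Hence they are invertible for sums of words.

Invertibility passes to subquotients of $M$. Indeed, the induced map is monic on a subobject and epic on a quotient, and its source and target have equal length by (F1).

Define $b_{M,X}=c_{M,X}$ and $b_{M,X^*}=((c_{M,X})^\flat)^{-1}$. Extend multiplicatively and additively to $b_{M,W}$ for sums of words $W$. These isomorphisms are natural in $M\in\mathcal Q$. By (3), $b_{W,W'}b_{W',W}=1$ on generators, and hence on all sums of words.

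Now let $M=M_1/M_2$ be a subquotient of $W'$, and $N=N_1/N_2$ a subquotient of $W$. The map $b_{W',W}$ carries $M_i\otimes W$ onto $W\otimes M_i$. Being inverse to $b_{W,W'}$, it also carries $W'\otimes N_j$ onto $N_j\otimes W'$. Taking intersections, it carries $M_i\otimes N_j$ onto $N_j\otimes M_i$. So it induces an isomorphism $b_{M,N}$ with $b_{N,M}b_{M,N}=1$.

This isomorphism is also induced by $b_{M,W}$. So it is natural in $M$ and independent of the presentation of $M$. By symmetry, the same holds for $N$. The hexagon identities are inherited from words. ∎

The dualizable objects of $\mathcal Q$ are closed under kernels and cokernels. Indeed, tensor product is exact, so the duality adjunctions show that $\ker f$ is dual to $\operatorname{coker}f^*$. They therefore form a rigid symmetric abelian category $\mathcal A$, which contains $\mathcal T$ and has $\operatorname{End}(\mathbf 1)=\mathbb C$. The length of $M^{\otimes n}$ is at most $(\dim M)^n$, where the dimension is taken in $\mathcal C$.

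**Deligne's theorem** [D, 0.5 and 0.6] states that a finitely tensor-generated rigid symmetric abelian $\mathbb C$-linear category, with $\operatorname{End}(\mathbf 1)=\mathbb C$ and such exponential bounds on lengths, is equivalent to $\operatorname{Rep}(G,\varepsilon)$. Here $G$ is an affine supergroup scheme, and $\varepsilon\in G(\mathbb C)$ satisfies $\varepsilon^2=1$ and induces the parity automorphism of $G$. The category $\operatorname{Rep}(G,\varepsilon)$ consists of the finite-dimensional super-representations on which $\varepsilon$ acts by parity.

The theorem applies to every finitely generated tensor subcategory of $\mathcal A$.

### 5.3. Commutative algebras

The following consequence of Theorem 3.1 will control both the odd part and the component group of $G$.

**Lemma 5.3.** *Let $\Lambda$ be a commutative algebra in $\mathcal Q$. If some nonzero $Z\in\mathcal T_\gamma$ is a $\Lambda$-module in $\mathcal Q$, then there is an algebra morphism $\Lambda\to\mathbf 1$.*

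*Proof.* Replace $\Lambda$ by its image in $\operatorname{End}(Z)\in\mathcal D_1$. Let $\widetilde\Lambda$ be the largest $U$-submodule of $\operatorname{End}(Z)$ that maps to $\Lambda$ in $\mathcal Q$. Since the quotient functor is exact and monoidal, $\widetilde\Lambda$ is a unital subalgebra.

Choose a minimal nonzero subspace $Z_0\subseteq Z$ stable under $U$ and $\widetilde\Lambda$. By Theorem 3.1, $Z_0\cong P\otimes Q$, and $\widetilde\Lambda$ maps onto $E=\operatorname{End}(P)$. In $\mathcal Q$, the algebra $E$ is a quotient of $\Lambda$, so it is commutative.

*The module $P$ is simple.* Suppose that $0\ne P_0\subsetneq P$ is a submodule. Its annihilator $\mathfrak a\subset E$ is a nonzero $U$-stable left ideal, so $\mathfrak aE=E$. In $\mathcal Q$, commutativity gives $\mathfrak aE=E\mathfrak a=\mathfrak a$. Thus $E/\mathfrak a\cong\operatorname{Hom}_{\mathbb C}(P_0,P)$ is negligible. But the inclusion $P_0\to P$ spans a copy of $\mathbf 1$ in it, a contradiction.

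*The module $P$ belongs to $\mathcal S$.* Apply Lemma 4.1(c) and (b) to $Z_0\in\mathcal T_\gamma$. They show that $P$ is compatible with every simple $N$ that is compatible with all of $\mathcal S$. This applies first to each $N\in\mathcal S$, and then to $N=P$. By maximality, $P\in\mathcal S$.

So $P$ is an object of $\mathcal A$. By Deligne's theorem, $E=P\otimes P^*$ becomes the endomorphism algebra of a nonzero super vector space. Such an algebra is supercommutative only if it is one-dimensional. Hence $E\cong\mathbf 1$ in $\mathcal Q$. ∎

### 5.4. The group

Let $\mathcal A_0\simeq\operatorname{Rep}(G,\varepsilon)$ be the tensor subcategory of $\mathcal A$ generated by $V=X_1\oplus\cdots\oplus X_s$. Write $\overline M$ for the representation attached to $M\in\mathcal A_0$. Each $\overline{X_i}$ is irreducible, and $G$ acts faithfully on $\overline V$.

**Proposition 5.4.** *The supergroup $G$ is an ordinary algebraic group. Its identity component $G^\circ$ is reductive and acts irreducibly on every simple object of $\mathcal A_0$.*

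*Proof. The group is ordinary.* Suppose that some $\overline X=\overline{X_i}$ has dimension $(m|n)$ with $mn>0$. Consider the super-Grassmannian of quotients of $\overline X$ of rank $(m|0)$. Its only closed point is the quotient by the odd subspace. Its coordinate ring $\Lambda$ is an exterior algebra on $mn$ odd generators, with an action of $GL(\overline X)$.

Let $\mathcal U$ be the tautological quotient, a free $\Lambda$-module of rank $m$. Let $\mathbb S$ be the Schur functor of the partition with $m$ rows of length $n$. The surjection $\Lambda\otimes\overline X\to\mathcal U$ induces a nonzero equivariant map
$$\mathbb S(\overline X)\to\mathbb S(\mathcal U)=(\det\mathcal U)^{\otimes n}.$$
The source is an irreducible $GL(\overline X)$-module of dimension $2^{mn}$, by the factorization formula for hook Schur functions [BR]. The target has the same dimension, so the map is an isomorphism.

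Thus the nonzero homogeneous object $\mathbb S(X)$ of $\mathcal T$ is a $\Lambda$-module in $\mathcal Q$. By Lemma 5.3, $G$ fixes the closed point. So $G$ preserves the odd subspace of $\overline X$, contradicting irreducibility.

Each $\overline{X_i}$ is therefore purely even or purely odd. Hence $G\subseteq\prod_iGL(\overline{X_i})$ is an ordinary group, and $\varepsilon$ is central.

*The components.* Put $G'=G^\circ\langle\varepsilon\rangle$, and now let $\Lambda$ be the algebra of functions on the finite set $G/G'$. It is a commutative algebra in $\mathcal A_0$. Its decomposition by degree in $\mathcal Q$ makes it a $\Gamma$-graded algebra. It is finite-dimensional and reduced, and $\Gamma$ is torsion-free, so it is concentrated in the trivial degree.

The ring $\mathcal O(G)$ is generated by the matrix entries of $\overline V$ and $\det^{-1}$. So for large $k$, the $\Lambda$-module $\Lambda\otimes(\det\overline V)^{\otimes k}$ is a subquotient of a sum of tensor powers of $\overline V$. It is therefore isomorphic in $\mathcal Q$ to an object of $\mathcal T$. Apply Lemma 5.3 to a nonzero homogeneous component of it. We find that $G$ fixes a point of $G/G'$, so $G=G'$.

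Since $\varepsilon$ acts by a scalar on each irreducible representation, $G^\circ$ acts irreducibly on it. In particular $G^\circ$ has the faithful semisimple representation $\overline V$, so it is reductive. ∎

We use the classical fact that a tensor product of two nontrivial finite-dimensional irreducible representations of a simple Lie algebra is reducible. It implies:

> $(\ast)$ A tensor product of irreducible $G^\circ$-modules is irreducible if and only if each simple ideal of $\operatorname{Lie}G^\circ$ acts nontrivially on at most one factor.

**Proposition 5.5.** *Let $L\cong A\otimes B\cong C\otimes D$ be simple and tame, with $A$ prime. Then $A\mid C$ or $A\mid D$.*

*Proof.* Apply the construction to the family $A,B,C,D,L$.

If $\dim\overline A=1$, then $A$ is invertible in $\mathcal Q$. So $A\otimes L$ is simple in $\mathcal Q$, hence in $\mathcal C$, and Lemma 3.3 applies.

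Otherwise some simple ideal $\mathfrak h$ of $\operatorname{Lie}G^\circ$ acts nontrivially on $\overline A$. By $(\ast)$, it acts trivially on $\overline B$ and on one of $\overline C,\overline D$, say $\overline D$. Its image in $\operatorname{End}(\overline L)$ then lies in both $\overline{E_A}$ and $\overline{E_C}$, and it contains non-scalar operators.

The quotient functor is exact, so $E_A\cap E_C\ne\mathbb C1$ already in $\mathcal C$. By Corollary 3.2, $A$ and $C$ have a nontrivial common divisor. Since $A$ is prime, $A\mid C$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Take two prime factorizations of a simple module $L$. By Proposition 4.3, the tame factors have product $t(L)$ in both. By cancellation, the wild factors also have the same product $W$, and $t(W)=\mathbf 1$.

So we may assume that $L$ is tame or that $t(L)=\mathbf 1$. Both conditions pass to divisors. Repeated use of Proposition 5.5 or Proposition 4.4 gives $P_1\cong P'_j$ for some $j$. Cancel this factor and use induction on $r$. ∎

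*Proof of Corollary 2.* Given Theorem 1, it remains to show that $M_1\otimes\cdots\otimes M_s$ is simple whenever the $M_i$ and all $M_i\otimes M_j$, $i\ne j$, are simple. This is the theorem of [H]. It is sometimes quoted with a reality hypothesis [BMS, §3.1], so we include a proof without one.

Write $M_i=T_i\otimes W_i$ with $T_i=t(M_i)$ and $t(W_i)=\mathbf 1$. Section 5 applies to $T_1,\dots,T_s$. Put $T=T_1\otimes\cdots\otimes T_s$. By $(\ast)$, applied first to pairs, $\overline T$ is irreducible. Faithfulness on $\mathcal T$ gives $\operatorname{End}_U(T)=\mathbb C$, and the symmetry $c$ gives $T\cong\delta T$. So $T$ is simple by Lemma 2.1.

Each $W_j$ is compatible with every $T_i$, and with $W_i$ for $i\ne j$. By Proposition 4.2, tensoring successively with $W_1,\dots,W_s$ preserves simplicity. ∎

## 7. Proof of Theorem 3

**(1) Affine Hecke algebras.** Let $\mathcal H(r)$ be the affine Hecke algebra of $GL_r$ with parameter $q^2$, and write $\times$ for the induction product. Its simple modules $V_{\mathfrak s}$ are indexed by multisegments $\mathfrak s$ of total length $r$.

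Fix $n>r$. We use the following properties of the affine Schur–Weyl functors $\mathcal F$ from finite-dimensional $\mathcal H(r')$-modules, $r'\le r$, to $U'_q(\widehat{\mathfrak{sl}}_n)$-modules [CP3; DW, §6]:

- each functor is exact and fully faithful;
- $\mathcal F(M\times N)\cong\mathcal F(M)\otimes\mathcal F(N)$;
- $\mathcal F(V_{\mathfrak s})$ is simple, and its $k$-th Drinfeld polynomial has one linear factor for each segment of length $k$ in $\mathfrak s$, under a bijection between segments of length $k$ and linear polynomials with constant term 1.

Thus $\mathcal F$ is injective on isomorphism classes of simple modules of degree at most $r$.

It also preserves primes. Suppose that $\mathcal F(V_{\mathfrak s})\cong L'\otimes L''$ with both factors nontrivial. The factorization of the Drinfeld polynomials splits $\mathfrak s$ into nonempty multisegments $\mathfrak s',\mathfrak s''$ with $L'\cong\mathcal F(V_{\mathfrak s'})$ and $L''\cong\mathcal F(V_{\mathfrak s''})$. Full faithfulness gives $V_{\mathfrak s}\cong V_{\mathfrak s'}\times V_{\mathfrak s''}$.

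So $\mathcal F$ takes two prime factorizations of $V_{\mathfrak s}$ to two prime factorizations of $\mathcal F(V_{\mathfrak s})$. These agree by Theorem 1, and hence so do the original ones.

**(2) General linear groups.** By [Z], every irreducible representation is uniquely a product of irreducible representations supported on distinct inertial classes of cuspidal representations. Each prime is supported on one class, so it suffices to treat a single class. There the equivalences of [BK, Ch. 7] identify representations with modules over the algebras $\mathcal H(r)$, compatibly with induction. The parameter is a positive power of the residue cardinality of $F$, so (1) applies.

**(3) Dual canonical bases.** By [HL2, Theorem 1.2], there is a monoidal subcategory $\mathcal C_Q\subset\mathcal C$ whose complexified Grothendieck ring is $\mathbb C[N]$, with the simple classes corresponding to the dual canonical basis. Its simple objects are those whose Drinfeld tuples are monomials in a fixed set of fundamental tuples. They are therefore closed under taking divisors, and Theorem 1 applies. ∎

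Part (1) has a direct reading in terms of multipartitions. Let $D^{\underline\lambda}$ be a simple module over an Ariki–Koike algebra of integral type, inflated to $\mathcal H(r)$. Its multisegment consists of the column residual segments of $\underline\lambda$ [DW, Theorem 5.2.2]. Each integral multisegment $\mathfrak t$ has a standard multipartition $\underline\gamma_{\mathfrak t}$ with $V_{\mathfrak t}\cong D^{\underline\gamma'_{\mathfrak t}}$ [DW, Theorem 4.3.1]. We obtain:

**Corollary 7.1.** *The multiset of column residual segments of $\underline\lambda$ has exactly one partition, up to order, into multisegments $\mathfrak t_1,\dots,\mathfrak t_k$ such that*
$$D^{\underline\lambda}\cong D^{\underline\gamma'_{\mathfrak t_1}}\times\cdots\times D^{\underline\gamma'_{\mathfrak t_k}}$$
*with every factor prime.*
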